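\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}

\title{On the Liouville problem for steady solutions of the Navier-Stokes equations with bounded swirl}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract } Steady solutions of the Navier-Stokes equations in $\R^3$ which have finite Dirichlet integral and vanish at infinity are considered. We prove, with no symmetry assumption, that such a solution is zero if its swirl about some axis is bounded, or if one Cartesian component of the velocity belongs to $L_3$. Both conditions can be relaxed by a power.

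\bigskip
\noindent{\bf Mathematical subject classification}: 35Q30, 35B53, 76D05.

\section{Introduction}

Our subject is the steady 3D Navier-Stokes system
\begin{equation}\label{nse}
v\cdot\na v+\na q-\Delta v=0,\qquad \dv v=0\qquad\mbox{in }\R^3,
\end{equation}
supplemented by the conditions
\begin{equation}\label{D}
D=\int\limits_{\R^3}|\na v|^2dx<+\infty,\qquad v(x)\to0\quad\mbox{as }|x|\to\infty.
\end{equation}
Smooth solutions of (\ref{nse}), (\ref{D}) are called $D$-solutions. Whether every $D$-solution is zero is an old question, which arose from Leray's existence theory. The obstacle is the cubic energy flux through large spheres, which (\ref{D}) does not control. Galdi showed that the flux disappears in the limit if $v\in L_{9/2}(\R^3)$, see \cite[Theorem X.9.5]{G}. This corresponds to decay of all three components at the rate $|x|^{-2/3}$. For conditions on the growth of local norms of $v$, see for example \cite{T}.

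We ask what happens when only one component is under control. Write $x=(x',x_3)$ and $v=(v',v_3)$, let $\varrho,\varphi,x_3$ be cylindrical coordinates, and define the swirl by
$$f=\varrho v_\varphi=x_1v_2-x_2v_1.$$
The system is invariant under $v(x)\to\lambda v(\lambda x)$, $q(x)\to\lambda^2q(\lambda x)$, and so are the quantities
\begin{equation}\label{inv}
\sup\limits_{\R^3}|f|,\qquad \int\limits_{\R^3}|v_3|^3dx,\qquad\sup\limits_{\R^3}|x||v_3|.
\end{equation}
It is natural to expect that a $D$-solution is zero if any of them is finite.

The first quantity is of special interest, since it is controlled a priori in the axi-symmetric Cauchy problem. Korobkov, Pileckas, and Russo \cite{KPR} proved that axi-symmetric $D$-solutions with $f=0$ vanish. Chae and Weng \cite{CW} extended this to the cases when $f\to0$ at infinity or $f\in L_s(\R^3)$ with $2\le s<\infty$. A bounded swirl can be treated if the other components are $O(1/\varrho)$ as well \cite{KNSS}, or if the flow is periodic in $x_3$ \cite{LRZ}. All these results assume axial symmetry, as do the decay estimates and Liouville theorems in \cite{CPZ,Z,WY}. As far as we know, the case of a $D$-solution with merely bounded swirl has been open even under that assumption.

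For a Cartesian component, the best result known to us is due to Liu and Luo \cite{LL}. It requires $v_3$ to be in the weak Lebesgue space $L_{3/2,\infty}(\R^3)$, which corresponds to the decay $|x|^{-2}$. The spherical radial component is considered in \cite{V}.

We show that finiteness of any one of the quantities (\ref{inv}) is sufficient, with room to spare. None of the following statements assumes any symmetry or smallness.

\begin{theorem}\label{t1}
Let $v$ be a $D$-solution such that
\begin{equation}\label{swirl}
\liminf\limits_{R\to\infty}R^{1/2}\int\limits_{\R^3}\frac{f^2}{(|x|^2+R^2)^2}\,dx<+\infty.
\end{equation}
Then $v=0$. In particular, $v=0$ if $f$ is bounded, if $|f(x)|\le C(1+|x|)^{1/4}$, or if $v_\varphi\in L_4(\R^3)$.
\end{theorem}

\begin{theorem}\label{t2}
Let $v$ be a $D$-solution such that $v_3\in L_{10/3}(\R^3)$. Then $v=0$.
\end{theorem}

\begin{theorem}\label{t3}
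Let $v$ be a $D$-solution such that $|v_3(x)|\le C(1+|x|)^{-3/4}$ in $\R^3$. Then $v=0$.
\end{theorem}

Since $D$-solutions are bounded, Theorem \ref{t2} covers $v_3\in L_{s,\infty}(\R^3)$ for every $s<10/3$, and thus contains the one-component theorem of \cite{LL}. We do not reach Galdi's exponents, and we do not settle the Liouville problem for arbitrary $D$-solutions, even axi-symmetric ones.

The theme of controlling the whole flow by part of the velocity comes from the work of Seregin and \v Sver\'ak \cite{SS} on Type I singularities. There, a scale-invariant bound is imposed on the meridional part of the velocity only. A scalar quantity obeying a maximum principle, namely $f$, supplies the missing information, and bounds for the scaled energy of the whole flow follow. We go in the opposite direction, from the swirl to the rest of the flow. Our scalar quantity is the Bernoulli pressure
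$$\Phi=q+\tfrac12|v|^2.$$

Let us describe the two mechanisms informally. The maximum principle gives $\Phi\le0$, so the pressure is low wherever the fluid moves fast. A region of low pressure around a line has to be sustained by rotation about that line. Proposition \ref{p1} expresses this as an exact identity, with the swirl on one side and nonnegative terms on the other. The identity bounds $\Phi$ in $L_1$ on large balls, and this is enough to control the energy flux.

If it is $v_3$ that is small, the third equation in (\ref{nse}) says that horizontal averages of $q$ vary slowly in $x_3$. A region of low pressure must then be a long vertical column. On the other hand, the integral of $|q|$ along any line is bounded by a multiple of $D$. Comparing the two facts, we get a bound for the pressure, and hence for the kinetic energy, on horizontal discs.

Several ingredients are known. The integrability of $\na^2q$, and the idea of combining the sign of $\Phi$ with the radial momentum balance, are taken from \cite{KPR}. Our test field is a regularization of the field $(x',0)/\varrho^2$ which underlies that argument. Weighted identities for a pressure of one sign were used in regularity theory in \cite{SS2}. Test functions adapted to a flat layer were used for one-component regularity criteria in \cite{ChW}.

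\section{Preliminaries}

We denote by $B(R)$ the ball of radius $R$ centered at the origin and by $\|\cdot\|_s$ the norm of $L_s(\R^3)$. Absolute constants are denoted by $c$. Constants which may depend on the solution are denoted by $C$. Integrals in $dx$ are taken over $\R^3$, and integrals in $dx'$ over $\R^2$, unless stated otherwise.

Throughout the paper $v$ is a $D$-solution. By the Sobolev and Hardy inequalities,
\begin{equation}\label{sob}
\|v\|_6^2+\int\frac{|v|^2}{|x|^2}\,dx\le cD.
\end{equation}
By \cite[Theorem X.5.1]{G}, the additive constant in the pressure can be chosen so that $v$, $q$, and each of their derivatives tend to zero at infinity. We always make this choice.

The following two identities are direct consequences of (\ref{nse}):
\begin{equation}\label{en}
|\na v|^2=\dv\Big(\na\frac{|v|^2}2-\Phi v\Big),
\end{equation}
$$\Delta\Phi-v\cdot\na\Phi=|\na\wedge v|^2.$$
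Since $\Phi$ vanishes at infinity, the second identity and the maximum principle give the well-known inequality $\Phi\le0$. Setting $\Pi=-q$, we therefore have
\begin{equation}\label{sign}
\tfrac12|v|^2\le\Pi,\qquad 0\le-\Phi\le\Pi.
\end{equation}
For $i=1,2,3$ and $t\in\R$, let
$$m_i(t)=\sup\{\Pi(x)\,:\,x_i=t\}.$$

\begin{lemma}\label{l1}
We have
\begin{equation}\label{press}
\|q\|_3+\|\na q\|_{3/2}+\|\na^2q\|_1\le cD,
\end{equation}
\begin{equation}\label{m}
\int\limits_{\R}m_i(t)\,dt\le cD,\qquad i=1,2,3.
\end{equation}
\end{lemma}

The proof is standard and is given in the Appendix. Our first use of (\ref{m}) is an estimate of the energy flux.

\begin{lemma}\label{l2}
Let $\varepsilon(R)=\sum_{i=1}^3\int_{|t|>R}m_i(t)\,dt$. Then, for any $R>0$,
\begin{equation}\label{flux}
\int\limits_{B(R)}|\na v|^2dx\le c\sqrt{\varepsilon(R)}\,\Big(\sqrt D+R^{-3/2}\int\limits_{B(4R)}|\Phi|\,dx\Big).
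\end{equation}
\end{lemma}

\noindent\textsc{Proof} Fix $i$, and let $\Sigma_t$ be the square $\{x_i=t,\ |x_j|<2R\mbox{ for }j\ne i\}$. It lies in $B(4R)$ if $|t|<2R$. Consider the inequalities
$$m_i(t)\le\frac{4\varepsilon(R)}R,\qquad\int\limits_{\Sigma_t}|\na v|^2dS\le\frac{4D}R,\qquad\int\limits_{\Sigma_t}|\Phi|\,dS\le\frac4R\int\limits_{B(4R)}|\Phi|\,dx.$$
By Chebyshev's inequality, each of them fails on at most a quarter of the interval $]R,2R[$. The same is true for $]-2R,-R[$. So all three hold at some $t_i^+\in\,]R,2R[$ and at some $t_i^-\in\,]-2R,-R[$.

The box $K=\prod_i\,]t_i^-,t_i^+[$ contains $B(R)$, and each of its faces is contained in one of the chosen squares. By (\ref{sign}), $|v|\le c\sqrt{\varepsilon(R)/R}$ on $\pa K$. Integrating (\ref{en}) over $K$, we find
$$\int\limits_K|\na v|^2dx\le c\sqrt{\frac{\varepsilon(R)}R}\int\limits_{\pa K}(|\na v|+|\Phi|)\,dS.$$
The area of $\pa K$ is at most $cR^2$, so $\int_{\pa K}|\na v|\,dS\le c\sqrt{RD}$. Estimate (\ref{flux}) follows. Lemma \ref{l2} is proved.

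\section{Estimates in Terms of One Component}

We start with the swirl.

\begin{pro}\label{p1}
For $R>0$, let $h=(|x|^2+R^2)^{-1}$ and $\xi=h\,(x_1,x_2,0)$. Then
\begin{equation}\label{id}
\int h^2\Big((x\cdot v)^2+R^2v_3^2+2(x_3^2+R^2)|\Phi|\Big)dx=\int h^2f^2dx+\int v\cdot\Delta\xi\,dx,
\end{equation}
and all the integrals converge absolutely. Moreover,
\begin{equation}\label{Phi}
R^{-3/2}\int\limits_{B(4R)}|\Phi|\,dx\le c\Big(R^{1/2}\int h^2f^2dx+\sqrt D\Big).
\end{equation}
\end{pro}

\noindent\textsc{Proof} Put $a^2=x_3^2+R^2$, so that $h^{-1}=\varrho^2+a^2$. Differentiation gives
$$v\otimes v:\na\xi=h|v'|^2-2h^2(x'\cdot v')(x\cdot v),\qquad\dv\xi=2a^2h^2,$$
and $|\na^k\xi|\le ch^{(k+1)/2}$ for $k=0,1,2$.

We first check integrability. The function $h|v|^2$ is integrable by (\ref{sob}). Since $\int a^2h^2dx'=\pi$ for each $x_3$, the function $q\,\dv\xi$ is integrable by (\ref{m}). Finally, by H\"older's inequality,
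\begin{equation}\label{visc}
\int|v||\Delta\xi|\,dx\le c\|v\|_6\Big(\int h^{9/5}dx\Big)^{5/6}\le c\sqrt D\,R^{-1/2}.
\end{equation}

Now multiply (\ref{nse}) by $\theta(|x|/L)\xi$ and integrate by parts. Here $\theta$ is a smooth cut-off function with $0\le\theta\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. The terms containing derivatives of $\theta$ are supported in $A_L=B(2L)\setminus B(L)$ and are bounded by
$$c\int\limits_{A_L}\Big(\frac{|v|^2+|q|}{L^2}+\frac{|v|}{L^3}\Big)dx\le c\Big(\|v\|^2_{L_6(A_L)}+\|q\|_{L_3(A_L)}+L^{-1/2}\|v\|_6\Big).$$
This tends to zero as $L\to\infty$. Hence
\begin{equation}\label{weak}
\int(v\otimes v:\na\xi+q\,\dv\xi+v\cdot\Delta\xi)\,dx=0.
\end{equation}
We substitute $q=\Phi-\frac12|v|^2$ and use the relation $\varrho^2|v'|^2=(x'\cdot v')^2+f^2$. The sum of the first two terms in (\ref{weak}), divided by $h^2$, becomes
\begin{align*}
&(\varrho^2+a^2)|v'|^2-2(x'\cdot v')(x\cdot v)-a^2|v|^2+2a^2\Phi\\
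&\qquad=f^2-(x'\cdot v')^2-2x_3v_3\,(x'\cdot v')-a^2v_3^2+2a^2\Phi\\
&\qquad=f^2-(x\cdot v)^2-R^2v_3^2+2a^2\Phi.
\end{align*}
As $\Phi\le0$, identity (\ref{id}) follows. In $B(4R)$ we have $a^2h^2\ge(17R)^{-2}$, so (\ref{id}) and (\ref{visc}) imply (\ref{Phi}). Proposition \ref{p1} is proved.

\medskip
We turn to the component $v_3$. Given $b\in\R^2$ and $\lambda\ge1$, set
$$\psi(x')=\Big(1+\frac{|x'-b|^2}{\lambda^2}\Big)^{-2},$$
$$P(t)=\int\Pi(x',t)\psi\,dx',\qquad W(t)=\Big(\int v_3^2(x',t)\psi\,dx'\Big)^{1/2}.$$
Notice that $|\na\psi|\le c\psi/\lambda$, $|\Delta\psi|\le c\psi/\lambda^2$, and $\int\psi\,dx'=\pi\lambda^2$.

\begin{lemma}\label{l3}
For any bounded interval $I\subset\R$,
\begin{equation}\label{col}
\sup\limits_IP\le c\Big[\frac{\lambda^2D}{|I|}+\Big(\frac1\lambda\int\limits_IW\,dt\Big)^2+\sup\limits_IW^2+1\Big].
\end{equation}
\end{lemma}

\noindent\textsc{Proof} Let ${\rm div}'$ and $\Delta'$ act in $x'$. The third component of the momentum equation reads
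$$\pa_3(q+v_3^2-\pa_3v_3)=-{\rm div}'(v_3v')+\Delta'v_3.$$
We multiply it by $\psi$ and integrate over the plane $x_3=t$. This is legitimate because $v$, $q$, and their derivatives are bounded. By incompressibility, $\int\pa_3v_3\,\psi\,dx'=\int v'\cdot\na\psi\,dx'$. So the function
$$Y=P-W^2+\int v'\cdot\na\psi\,dx'$$
satisfies
$$\frac{dY}{dt}=-\int v_3\,(v'\cdot\na\psi+\Delta\psi)\,dx'.$$
By (\ref{sign}), $\int|v|^2\psi\,dx'\le2P$. Therefore
$$\Big|\int v'\cdot\na\psi\,dx'\Big|\le c\sqrt P,\qquad\Big|\frac{dY}{dt}\Big|\le\frac c\lambda W(\sqrt P+1).$$

Since $P\le\pi\lambda^2m_3$, estimate (\ref{m}) provides $t_0\in I$ with $P(t_0)\le c\lambda^2D/|I|$. Let $P_*=\sup_IP$, which is finite. Integrating from $t_0$ to an arbitrary $t\in I$, we obtain
$$P(t)\le P(t_0)+W^2(t)+c\sqrt{P_*}+\frac c\lambda(\sqrt{P_*}+1)\int\limits_IW\,dt.$$
Taking the supremum over $t$ and applying Young's inequality, we arrive at (\ref{col}). Lemma \ref{l3} is proved.

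\begin{pro}\label{p2}
Under the assumptions of Theorem \ref{t2} or of Theorem \ref{t3},
\begin{equation}\label{disc}
\int\limits_{|x'-b|<\lambda}\Pi(x',t)\,dx'\le C\lambda^{2/3}
\end{equation}
for all $b\in\R^2$, $t\in\R$, and $\lambda\ge1$, with $C$ independent of $b$, $t$, and $\lambda$.
\end{pro}

\noindent\textsc{Proof} Let $I$ be any interval of length $\lambda^{4/3}$. We have $\lambda^2/|I|=\lambda^{2/3}$, and $\psi\ge1/4$ on the disc in (\ref{disc}). By Lemma \ref{l3}, it is enough to show that
\begin{equation}\label{W}
\frac1\lambda\int\limits_IW\,dt\le C\lambda^{1/3},\qquad\sup\limits_\R W\le C\lambda^{1/4}.
\end{equation}

Suppose first that $v_3\in L_{10/3}(\R^3)$. H\"older's inequality in $x'$, and then in $t$, gives
$$\int\limits_JW\,dt\le c\lambda^{2/5}|J|^{7/10}\|v_3\|_{10/3}$$
for any interval $J$. With $J=I$, this is the first bound in (\ref{W}). Next, $W$ is locally Lipschitz and $|dW/dt|\le\|\pa_3v_3(\cdot,t)\|_{L_2(\R^2)}$. So, for $t\in J$,
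$$W(t)\le C\lambda^{2/5}|J|^{-3/10}+\sqrt{|J|D}.$$
The choice $|J|=\lambda^{1/2}$ gives the second bound.

Now suppose that $|v_3|\le C(1+|x|)^{-3/4}$. Then $W(t)\le C\lambda|t|^{-3/4}$, and so $\lambda^{-1}\int_IW\,dt\le C|I|^{1/4}=C\lambda^{1/3}$. Treating the regions $|x'|<\lambda$ and $|x'|\ge\lambda$ separately, we also find
$$W^2(t)\le C\int|x'|^{-3/2}\psi\,dx'\le C\lambda^{1/2}.$$
Proposition \ref{p2} is proved.

\medskip
The last estimate of this section improves the integrability in (\ref{disc}). For $0<R\le\lambda$, let
$$\mathcal C(\lambda,R)=\{|x'|<2\lambda,\ |x_3|<2R\}.$$

\begin{lemma}\label{l4}
Assume (\ref{disc}). Then, for $1\le r\le3/2$ and $1\le\delta\le\lambda$,
\begin{equation}\label{r}
\int\limits_{\mathcal C(\lambda,R)}\Pi^r\,dx\le C\Big(\delta^{3-r}+R\lambda^{2/3}\delta^{-4(r-1)/3}\Big).
\end{equation}
\end{lemma}

\noindent\textsc{Proof} Let $\Pi_\delta(x)$ be the mean value of $\Pi$ over the horizontal disc of radius $\delta$ centered at $x$. By (\ref{disc}),
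$$0\le\Pi_\delta\le C\delta^{-4/3},\qquad\int\limits_{\mathcal C(\lambda,R)}\Pi_\delta\,dx\le\int\limits_{\{|x'|<3\lambda,\,|x_3|<2R\}}\Pi\,dx\le CR\lambda^{2/3}.$$
Thus the integral of $\Pi_\delta^r$ over $\mathcal C(\lambda,R)$ is bounded by the second term in (\ref{r}).

Linear functions are unchanged by this averaging. So Taylor's formula and (\ref{press}) give
$$\|\Pi-\Pi_\delta\|_1\le c\delta^2\|\na^2q\|_1\le C\delta^2,\qquad\|\Pi-\Pi_\delta\|_{3/2}\le\delta\|\na q\|_{3/2}\le C\delta.$$
By H\"older's inequality, $\|\Pi-\Pi_\delta\|_r^r\le C\delta^{3-r}$. Lemma \ref{l4} is proved.

\section{Proof of Theorems \ref{t1}, \ref{t2}, and \ref{t3}}

\textsc{Proof of Theorem \ref{t1}} Combining (\ref{flux}) and (\ref{Phi}), we see that every $D$-solution satisfies
$$\int\limits_{B(R)}|\na v|^2dx\le c\sqrt{\varepsilon(R)}\,\Big(\sqrt D+R^{1/2}\int h^2f^2dx\Big).$$
By (\ref{m}), $\varepsilon(R)\to0$ as $R\to\infty$. By (\ref{swirl}), the last factor is bounded along some sequence $R_k\to\infty$. Hence $D=0$, and so $v=0$.

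It remains to verify (\ref{swirl}) in the particular cases. If $|f|\le C(1+|x|)^{1/4}$, which includes bounded $f$, then for $R\ge1$
$$\int h^2f^2dx\le C\int h^{7/4}dx\le CR^{-1/2}.$$
If $v_\varphi\in L_4(\R^3)$, then
$$\int h^2f^2dx\le\int hv_\varphi^2\,dx\le\|v_\varphi\|_4^2\|h\|_2\le CR^{-1/2}.$$
Theorem \ref{t1} is proved.

\medskip
\noindent\textsc{Proof of Theorems \ref{t2} and \ref{t3}} In both cases (\ref{disc}) and (\ref{r}) are available. For $\lambda\ge1$, we choose
$$R=\lambda^{3/4},\qquad\delta=\lambda^{13/20},\qquad\zeta(x)=\theta(|x'|/\lambda)\,\theta(|x_3|/R),$$
with $\theta$ as in the proof of Proposition \ref{p1}, and write $\mathcal C=\mathcal C(\lambda,R)$. Multiplying (\ref{en}) by $\zeta$ and using (\ref{sign}), we get
\begin{align*}
\int\zeta|\na v|^2dx&=\int\Big(\frac{|v|^2}2\Delta\zeta+\Phi\,v\cdot\na\zeta\Big)dx\\
&\le\frac c{R^2}\int\limits_{\mathcal C}\Pi\,dx+\frac c\lambda\int\limits_{\mathcal C}\Pi^{3/2}dx+\frac cR\int\limits_{\mathcal C\cap\{|x_3|>R\}}\Pi|v_3|\,dx.
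\end{align*}
Denote the three terms on the right by $I_1$, $I_2$, $I_3$. The left-hand side tends to $D$ as $\lambda\to\infty$, so we have to show that each $I_j$ tends to zero.

By (\ref{disc}),
$$I_1\le CR^{-1}\lambda^{2/3}=C\lambda^{-1/12}.$$
By (\ref{r}) with $r=3/2$,
$$I_2\le\frac C\lambda\Big(\delta^{3/2}+R\lambda^{2/3}\delta^{-2/3}\Big)=C\Big(\lambda^{-1/40}+\lambda^{-1/60}\Big).$$

Under the assumption of Theorem \ref{t2}, we estimate $I_3$ by H\"older's inequality and (\ref{r}) with $r=10/7$:
\begin{align*}
I_3^{10/7}&\le c\|v_3\|_{10/3}^{10/7}R^{-10/7}\int\limits_{\mathcal C}\Pi^{10/7}dx\\
&\le CR^{-10/7}\Big(\delta^{11/7}+R\lambda^{2/3}\delta^{-4/7}\Big)=C\Big(\lambda^{-1/20}+\lambda^{-11/420}\Big).
\end{align*}

Under the assumption of Theorem \ref{t3}, we have $|v_3|\le C(R+|x'|)^{-3/4}$ for $|x_3|>R$. We split each horizontal plane into the disc $|x'|<R$ and dyadic annuli, and apply (\ref{disc}) to each piece. This gives
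$$I_3\le C\sum\limits_{k=0}^\infty(2^kR)^{2/3-3/4}\le CR^{-1/12}.$$

In both cases $D=0$, and so $v=0$. Theorems \ref{t2} and \ref{t3} are proved.

\section{Appendix: Proof of Lemma \ref{l1}}

Let $\mathcal R_i$ be the Riesz transforms, and sum over repeated indices. The function $q_0=\mathcal R_i\mathcal R_j(v_iv_j)$ satisfies $\|q_0\|_3\le c\|v\|_6^2\le cD$. The difference $q-q_0$ is harmonic, and its mean values over unit balls tend to zero at infinity. Hence $q=q_0$. It follows that
$$\pa_kq=\mathcal R_k\mathcal R_j(v\cdot\na v_j),\qquad\pa_k\pa_lq=\mathcal R_k\mathcal R_l(\pa_jv\cdot\na v_j).$$
The first formula gives $\|\na q\|_{3/2}\le c\|v\|_6\|\na v\|_2\le cD$.

For the second, we use the theorem of Coifman, Lions, Meyer, and Semmes \cite{CLMS}: if $E,F\in L_2(\R^3;\R^3)$, $\dv E=0$, and $\na\wedge F=0$, then $E\cdot F$ belongs to the Hardy space $\mathcal H^1(\R^3)$, with norm at most $c\|E\|_2\|F\|_2$. We apply it to $E=\pa_jv$ and $F=\na v_j$. The Riesz transforms are bounded on $\mathcal H^1\subset L_1$, so $\|\na^2q\|_1\le cD$. This proves (\ref{press}).

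To prove (\ref{m}), integrate $\pa_1\pa_2q$ over a rectangle in the plane $x_3=t$ with one vertex at $(x',t)$, and let the other three vertices go to infinity. Since $q$ vanishes at infinity,
$$m_3(t)\le\int|\pa_1\pa_2q(x',t)|\,dx'.$$
Integration in $t$ gives (\ref{m}) for $i=3$, and the other two cases are the same. Lemma \ref{l1} is proved.

\end{document}
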